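# Near-Ground States of Quantum Spin Glasses Have Logarithmic-Depth Circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the circuit complexity of near-ground states of mean-field quantum spin glasses. These models include the random $p$-local Pauli Hamiltonian, the Heisenberg spin glass, and the transverse-field Sherrington–Kirkpatrick model. For the Pauli model with large $p$, Al-Ghattas and Gamarnik proved that near-ground states require depth $\Omega(\log n)$. They conjectured that no circuit of polynomial size prepares them, even with arbitrarily many ancillas.

We disprove the conjecture for the mean-field model. For every fixed $p\ge2$ and $\varepsilon>0$, with high probability some circuit of size $O(n^p)$ and depth $O(\log n)$ prepares a state whose energy per qubit is within $\varepsilon$ of the optimum. The size is linear in the number of couplings, and the depth matches the lower bound.

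The proof does not compute the ground state energy. We first show that, given a suitable list of local magnetizations, a near-ground state of one instance can be carried to a near-ground state of an independent instance in constant time. We then replace the first instance by a constant number of private ancillas at each qubit.

## 1 Introduction

We consider random Hamiltonians on $n$ qubits of the form
$$H=n^{-\frac{p-1}2}\sum_{I=(i_1<\dots<i_p)}\ \sum_{a\in[3]^p}J_{I,a}\,\sigma^{a_1}_{i_1}\cdots\sigma^{a_p}_{i_p}+\sum_{i=1}^n b\cdot\sigma_i. \tag{1}$$
Here $\sigma_i=(\sigma_i^1,\sigma_i^2,\sigma_i^3)$ are the Pauli matrices at site $i$. The tensors $J_I\in(\mathbb R^3)^{\otimes p}$ are independent centered Gaussians with covariance $\Xi$. The parameters $p\ge2$, $\Xi$ and $b\in\mathbb R^3$ are fixed. Three standard examples are:

1. the *quantum $p$-spin glass*, where $\Xi$ is the identity and $b=0$;
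2. the *Heisenberg spin glass*, where $p=2$ and $J_I$ is a Gaussian multiple of the $3\times3$ identity;
3. the *transverse-field models*, where only $a=(3,\dots,3)$ appears and $b$ points along the first axis.

Following the literature, we maximize the energy. A near-ground state is a state with energy at least $\lambda_{\max}(H)-\varepsilon n$.

The ground state of a classical spin glass is a string of $n$ bits. It may be hard to find, but it is easy to prepare once known. In the quantum case it is not clear that any near-ground state has a short description. For large $p$, product states capture only a vanishing fraction of the energy of the quantum $p$-spin glass [AGK25, ACKK25]. Circuits of depth $c\log n$ do no better than product states [AG26].

This led Al-Ghattas and Gamarnik to conjecture that "near-ground states of quantum $p$-spin glasses cannot be prepared by polynomial-size circuits, even with arbitrary ancillas" [AG26, Section 1.3]. Random dense Hamiltonians would then be a natural source of complex low-energy states. How complex are these states?

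### 1.1 Our contributions

A circuit applies arbitrary two-qubit gates to $|0\cdots0\rangle$ and outputs the reduced state of its first $n$ qubits. This is the model of [AG26]. Let $\mathcal C_K$ be the set of outputs of circuits of size at most $Kn^p$ and depth at most $K\log n$.

**Theorem 1.1 (Main theorem).** *For every $p\ge2$, $\Xi$, $b$ and $\varepsilon>0$ there is a constant $K$ such that, with probability $1-o(1)$, some $\rho\in\mathcal C_K$ satisfies*
$$\operatorname{Tr}\rho H\ge\lambda_{\max}(H)-\varepsilon n.$$

Al-Ghattas and Gamarnik show that for all sufficiently large $p$, circuits of depth at most $c\log n$ miss the optimal energy per qubit by a positive constant, whatever the number of ancillas. The two results together determine the depth.

**Corollary 1.2.** *For the quantum $p$-spin glass with $p$ large and $\varepsilon$ small, the minimum depth needed to prepare a near-ground state is $\Theta(\log n)$ with high probability.*

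The description of the circuit is also a *classical* witness for the energy, which a quantum computer can check in polynomial time. The proof of Theorem 1.1 has three parts.

**The classical part.** We maximize the energy plus a small reward $\kappa|\langle\sigma\rangle|^2$ for magnetization, and expand $H$ around the optimal magnetization $m$. The remaining Hamiltonian has quadratic growth: moving the magnetization by $x$ costs at least $\kappa|x|^2$. We show that its top energy and its quadratic growth both survive when the couplings are resampled with $m$ fixed. So we may treat $m$ as independent of the couplings.

**Rotating the disorder.** Suppose we are given a low-temperature Gibbs state for independent couplings $J^0$. We move to the target couplings $J^1$ along $\cos\theta\,J^0+\sin\theta\,J^1$ while cooling the qubits. We show that energy is lost only through magnetization that persists over long times. By quadratic growth, the rate of loss is then at most a constant times the energy already lost. Grönwall's inequality keeps the total loss small (Theorem 5.1). No spectral gap is needed.

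**Removing the environment.** The rotation starts from a state that we cannot prepare. However, it uses $J^1$ only through a constant number of layers of commuting gates. In any slightly noisy protocol of this kind, everything other than those layers can be replaced by independent constant-size devices, one per qubit, without loss of energy (Theorem 4.4). The result is the desired circuit.

**Conclusion.** The entanglement in near-ground states of (1) can be produced by constantly many layers of commuting gates. Our theorem asserts existence only: it does not give an efficient algorithm for finding $m$, and $K$ is obtained by compactness. We also do not treat the diluted models considered in [AG26].

### 1.2 Related work

**Comparison with prior work.** The quantum $p$-spin glass was studied by Erdős and Schröder [ES14], and its product-state energy by Anschuetz, Gamarnik and Kiani [AGK25]. The earlier efficient preparations known to us reach a $p$-dependent fraction of the optimum. For example, the dissipative algorithm of Basso, Chen and Dalzell reaches a fraction $\Omega(p^{-1/2})$ [BCD24]. For the transverse-field model, Schindler et al. give a variational ansatz supported by numerics [SGS+22].

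Al-Ghattas, Gamarnik and Kiani [AGK26] show that order $n^2/\log n$ gates are needed to beat product states. They also show that, for large $p$, near-ground states require depth $\Omega(n/\log n)$ on $O(n)$ qubits. So Theorem 1.1 must use superlinearly many ancillas. The hardness results of [Ans25, ZKA25] concern stable algorithms, whereas our choice of $m$ may depend on $J$ arbitrarily.

**Spin glass techniques.** Centering at the magnetization to obtain uniform concentration comes from the generalized TAP approach [Sub18, CPS23]. It also underlies the lower bound of [AG26]. Lemma 3.4 measures a few qubits, as in [BH16]. The variance bound in Lemma 3.7 uses a Hermite expansion, as in Chatterjee's proof of superconcentration [Cha09]. Its power counting, in which only index patterns with a tree component can be large, is of the kind used for iterative algorithms in [BLM15, JP24].

**Quantum dynamics.** Following a path of Hamiltonians by evolving for random times is due to Boixo, Knill and Somma [BKS09]. Averaging commuting layers over Gaussian couplings, and solving the resulting equations in causal order, is standard in the analysis of the QAOA [FGGZ22, BFM+22]. See [BKS+26] for a cavity treatment. A de Finetti theorem for quantum processes appears in [CBS24]. We derive the version we need from the theorem for states.

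### 1.3 Organization of the paper

Section 2 collects background. Section 3 reduces Theorem 1.1 to Proposition 3.3, in which the magnetization is deterministic. Section 4 shows how to remove the environment. Section 5 analyzes the rotation and proves Proposition 3.3. Appendix A contains two deferred proofs.

## 2 Preliminaries

The letter $C$ denotes constants depending only on $(p,\Xi,b)$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $n\to\infty$ with all other parameters fixed. We write $\langle X\rangle_\rho=\operatorname{Tr}\rho X$, and $|\cdot|$ for the Euclidean norm. We take $J_I=\Xi^{1/2}g_I$ with $g$ standard Gaussian.

**Lemma 2.1.** *Let $B_k$ be fixed Hermitian operators on $n$ qubits and $g_k$ independent standard Gaussians. For any state $\rho$ depending on $g$,*
$$\Big|\mathbb E\sum_kg_k\langle B_k\rangle_\rho\Big|\le\Big(2n\,\mathbb E\sum_k\langle B_k^2\rangle_\rho\Big)^{1/2}.$$

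*Proof.* Let $X=\lambda\sum g_kB_k-\frac{\lambda^2}2\sum B_k^2$. Lieb's concavity theorem gives $\mathbb E\operatorname{Tr}e^X\le2^n$ [Tro12]. Hence $\mathbb E\langle X\rangle_\rho\le\mathbb E\log\operatorname{Tr}e^X\le n$. Optimize over $\lambda\in\mathbb R$. ∎

**Lemma 2.2 (Paouris–Valettas [PV18]).** *There is a universal $c>0$ such that every convex square-integrable function $f$ of a standard Gaussian vector satisfies $\Pr(f<\mathbb Ef-t\sqrt{\operatorname{Var}f})\le e^{-ct^2}$ for all $t>1$.*

**Lemma 2.3 (Quantum de Finetti [HM76]).** *Let $\omega_n$ be permutation-invariant states on $(\mathbb C^d)^{\otimes n}$, with $d$ fixed. There are a subsequence and a probability measure $\nu$ on states of $\mathbb C^d$ such that, for every $k$, the $k$-site marginals converge to $\int\omega^{\otimes k}d\nu$.*

**Colors.** Split $[n]$ into $R$ intervals of nearly equal length, called colors. Call $I$ *rainbow* if its sites have distinct colors. At most $Cn^p/R$ tuples are not rainbow. By Lemma 2.1 and Gaussian concentration, their contribution to $H$ has norm at most $Cn/\sqrt R$ with probability $1-o(1)$. **From now on we delete these tuples from $H$.**

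For $x\in\mathbb R^{3n}$, let $H_J(x)$ be the first term of (1) with $x$ in place of $\sigma$. Call $J$ *good* if:

- $\|H_J(\sigma)\|\le Cn$;
- for each $i$, the sum of the terms containing $i$ has norm at most $C\sqrt n$;
- as a $p$-linear form on $\mathbb R^{3n}$, $J$ is at most $C\sqrt n$ on unit vectors.

The last condition implies
$$|H_J(x)|\le Cn,\qquad|\nabla H_J(x)|\le C\sqrt n,\qquad\|\nabla^2H_J(x)\|\le C\qquad\text{for }|x|\le10\sqrt n.\tag2$$
By Lemma 2.1, Gaussian concentration and a net argument, $J$ is good with probability $1-o(1)$. The best constants in the three conditions have bounded second moments. The remaining $J$ therefore contribute $o(n)$ to every expected energy below.

## 3 The Classical Part

This section reduces Theorem 1.1 to a statement about deterministic magnetizations.

- Section 3.1 defines the centered Hamiltonian.
- Section 3.2 chooses the center for a given instance.
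- Section 3.3 resamples the couplings and proves the theorem.

### 3.1 Labellings

Fix $R$ and $\kappa,\delta\in(0,1)$, and put $N=R\lceil729\,\delta^{-9}\rceil$. Let $\Lambda=\Lambda(R,\delta)$ be the constant from Lemma 3.7. Choose $\delta'\in(0,\delta]$ with $3\Lambda\delta'^2\le\delta$.

**Definition 3.1.** There are $N$ *classes*, $N/R$ for each color. A *labelling* $w$ assigns each site a class of its own color. It also assigns each class $c$ vectors $m_c\in[-1,1]^3$ and $h_c\in[-1/\delta,1/\delta]^3$ with coordinates in $\delta'\mathbb Z$.

There are $O(N^n)$ labellings. We view $m$ and $h$ as vectors in $\mathbb R^{3n}$ that are constant on classes. Put $A=\sigma-m$, so that $\|A_i^a\|\le2$. Define
$$\bar H_J(x)=H_J(m+x)-H_J(m)-\nabla H_J(m)\cdot x=n^{-\frac{p-1}2}\sum_{I,a}J_{I,a}V_{I,a}(x),$$
where
$$V_{I,a}(x)=\sum_{T\subseteq[p],\,|T|\ge2}\ \prod_{j\in T}x_{i_j}^{a_j}\prod_{j\notin T}m_{i_j}^{a_j}.$$
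These polynomials are multilinear in distinct sites, so we may substitute $A$ for $x$. Set
$$G_J^0=\bar H_J(A)+h\cdot A,\qquad P=\frac1n\sum_{c,a}\Big(\sum_{i\in c}A_i^a\Big)^2,\qquad G_J=G_J^0-\Lambda P.$$
The penalty $P\succeq0$ keeps the average magnetization of class $c$ near $m_c$. Finally, define
$$F_w(J)=\max_\rho\big[\langle G_J\rangle_\rho+\kappa|\langle A\rangle_\rho|^2\big],\qquad\operatorname{corr}_w(\rho)=n^{-p}\sum_{I,a}\langle V_{I,a}(A)\rangle_\rho^2.$$
Expectations such as $\mathbb EF_w$ are always taken with $w$ held fixed.

**Definition 3.2.** A labelling is *$\zeta$-tight* if $\mathbb EF_w\le\mathbb E\lambda_{\max}(G_J)+\zeta n$.

Tightness is the quadratic growth condition from the introduction. Sections 4 and 5 prove the following.

**Proposition 3.3.** *For all $R$ and $\kappa,\delta,\zeta\in(0,1)$ there is $K$ with the following property. For all large $n$ and every $\zeta$-tight labelling $w$, there are states $\rho_J\in\mathcal C_K$ such that*
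$$\mathbb E\langle G_J\rangle_{\rho_J}\ge\mathbb EF_w-e^{C/\kappa}\zeta n.$$

### 3.2 Choosing a labelling

Quadratic growth forces near-optimal states to have small correlations.

**Lemma 3.4.** *Let $A=\sigma-m$ for some $m\in[-1,1]^{3n}$. Suppose that, for each $i$, the Hamiltonian $G$ is within $O(\sqrt n)$ in norm of an operator acting trivially on qubit $i$. Suppose also that $\langle G\rangle_\rho+\kappa|\langle A\rangle_\rho|^2\le E$ for all $\rho$. If $\langle G\rangle_{\rho_0}\ge E-\eta n$, then for $k\le p$,*
$$n^{-k}\sum_{\substack{i_1,\dots,i_k\text{ distinct}\\a_1,\dots,a_k}}\langle A_{i_1}^{a_1}\cdots A_{i_k}^{a_k}\rangle_{\rho_0}^2\le C\eta/\kappa+o(1).$$
*In particular, if $m$ comes from a labelling $w$, then $\operatorname{corr}_w(\rho_0)\le C\eta/\kappa+o(1)$.*

*Proof.* Fix $(i_j,a_j)$ for $j\ge2$ and measure these $k-1$ Paulis. This changes the mean of $G$ by $O(\sqrt n)$. Let $x$ be the mean of $A$ conditional on the outcome. Applying the hypothesis to each conditional state gives $\kappa\,\mathbb E|x|^2\le\eta n+o(n)$, where the expectation is over outcomes.

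The correlation in question equals $\mathbb E[Bx_{i_1}^{a_1}]$, where $B$ is a function of the outcome with $|B|\le2^k$. Square it, apply Jensen's inequality, and sum over $(i_1,a_1)$. ∎

When $J$ is good, the first hypothesis holds for every Hamiltonian to which we apply the lemma.

**Lemma 3.5.** *For large $n$ and good $J$, there are a labelling $w$, a number $E_*$ and a state $\rho_*$ such that:*

1. *$\langle G^0_J\rangle_\rho+\kappa|\langle A\rangle_\rho|^2\le E_*+C\delta n$ for every $\rho$;*
2. *$\langle G_J\rangle_{\rho_*}\ge E_*-C\delta n$ and $\operatorname{corr}_w(\rho_*)\le C\delta/\kappa$;*
3. *$\lambda_{\max}(H)-\langle H\rangle_\rho\le E_*-\langle G_J\rangle_\rho+C(\kappa+\delta)n$ for every $\rho$.*

*Proof.* Let $\rho_*$ maximize $\langle H\rangle_\rho+\kappa|\langle\sigma\rangle_\rho|^2$. Then $\langle H\rangle_{\rho_*}\ge\lambda_{\max}(H)-\kappa n$. Put
$$m^*=\langle\sigma\rangle_{\rho_*},\qquad A^*=\sigma-m^*,\qquad h^*=\nabla H_J(m^*)+(b,\dots,b)+2\kappa m^*.$$
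Define $G^*$ in the same way as $G^0_J$, using $(m^*,h^*)$, and let $E_*=\langle G^*\rangle_{\rho_*}$. The operator $H+2\kappa\,m^*\cdot A^*-G^*$ is a scalar, and hence
$$H+2\kappa\,m^*\cdot A^*-\langle H\rangle_{\rho_*}=G^*-E_*.\tag3$$
The maximality of $\rho_*$ therefore reads
$$\langle G^*\rangle_\rho+\kappa|\langle A^*\rangle_\rho|^2\le E_*\qquad\text{for all }\rho.\tag4$$

We now round. Clip the coordinates of $h^*$ to $[-1/\delta,1/\delta]$. Since $|h^*|^2\le Cn$, this changes $h^*$ by at most $C\delta n$ in $\ell^1$. Group the sites by their color and by the cell of a $\delta$-grid that contains $m_i^*$ and the clipped $h_i^*$. Let $m_c,h_c$ be the class averages, rounded toward zero to multiples of $\delta'$.

Then $\|m-m^*\|_\infty\le2\delta$ and $\|h-h^*\|_1\le C\delta n$. The term $H_J(\sigma)$ cancels in $G^0_J-G^*$, so (2) gives $\|G^0_J-G^*\|\le C\delta n$. Now (4) gives part 1. Equation (3) and $G_J\preceq G^0_J$ give part 3.

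Lemma 3.4, applied to (4) with $\eta=0$ and $k=2$, shows that $\langle(\sum_{i\in c}A_i^{*a})^2\rangle_{\rho_*}=o(n^2)$. Hence $\langle P\rangle_{\rho_*}\le3\delta'^2n+o(n)$, which gives the energy bound in part 2. The correlation bound follows from Lemma 3.4 applied to part 1. ∎

### 3.3 Resampling the couplings

The labelling in Lemma 3.5 depends on $J$, so we need estimates that hold for all labellings at once. For a deterministic set of states $\mathcal S$, let
$$F_w^{\mathcal S,\eta}(J)=\sup\{\langle G_J\rangle_\rho:\rho\in\mathcal S,\ \operatorname{corr}_w(\rho)\le\eta\}.$$

**Lemma 3.6.** *With probability $1-o(1)$, every $w$ for which this set of states is nonempty satisfies $|F_w^{\mathcal S,\eta}(J)-\mathbb EF_w^{\mathcal S,\eta}|\le Cn\sqrt{\eta\log N}$.*

*Proof.* The function is a supremum of affine functions of $g$ whose gradients have norm at most $C\sqrt{\eta n}$. Apply Gaussian concentration and a union bound. ∎

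The next estimate places no restriction on correlations. Its proof is in Appendix A.1.

**Lemma 3.7.** *If $\Lambda$ is large enough in terms of $R$ and $\delta$, then with probability $1-o(1)$ every labelling satisfies*
$$\mathbb EF_w\le\max_\rho\big[\langle G_J^0\rangle_\rho+\kappa|\langle A\rangle_\rho|^2\big]+C\delta n.$$

*Proof of Theorem 1.1.* Take $w$ and $E_*$ from Lemma 3.5. Part 1 of that lemma and Lemma 3.7 give $\mathbb EF_w\le E_*+C\delta n$. Part 2 and Lemma 3.6, with $\mathcal S$ the set of all states, give
$$\mathbb E\lambda_{\max}(G_J)\ge E_*-Cn\sqrt{\delta\log N/\kappa}.$$
Thus, for $\zeta=C\sqrt{\delta\log N/\kappa}$, the labelling $w$ is $\zeta$-tight and $\mathbb EF_w\ge E_*-\zeta n$.

Apply Proposition 3.3, and write $\zeta'=e^{C/\kappa}\zeta$. Let $J'$ be independent couplings. The variable $F_w(J')-\langle G_{J'}\rangle_{\rho_{J'}}$ is nonnegative with mean at most $\zeta'n$. So it is at most $2\zeta'n$ with probability at least $1/2$. If $J'$ is also good, Lemma 3.4 gives $\operatorname{corr}_w(\rho_{J'})\le\eta$, where $\eta=C\zeta'/\kappa$.

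Both $F_w$ and $F_w^{\mathcal C_K,\eta}$ have standard deviation $O(\sqrt n)$. It follows that
$$\mathbb EF_w^{\mathcal C_K,\eta}\ge\mathbb EF_w-3\zeta'n.$$

The constants $K$ and $\eta$ do not depend on $J$, so we can apply Lemma 3.6 again, now with $\mathcal S=\mathcal C_K$. Together with part 3 of Lemma 3.5, this yields $\rho\in\mathcal C_K$ with
$$\lambda_{\max}(H)-\langle H\rangle_\rho\le C\Big(\kappa+\delta+\zeta'+\sqrt{\zeta'\log N/\kappa}\Big)n.$$
Restoring the tuples that are not rainbow adds $Cn/\sqrt R$. Choose $R$ large and $\kappa$ small, and then let $\delta\to0$. Since $\log N$ grows only like $\log(1/\delta)$, the remaining terms tend to zero. ∎

## 4 Removing the Environment

In this section the labellings are deterministic and *convergent*: the vectors $m_c,h_c$ do not depend on $n$, and the fraction of sites in class $c$ tends to a limit $f_c$.

- Section 4.1 shows that noisy processes look like mixtures of independent one-site processes.
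- Section 4.2 uses this to turn protocols into circuits.

### 4.1 Noisy processes

**Definition 4.1.** A *process* starts from any state of $n$ qubits and an environment. It passes through $D$ *slots*, with arbitrary channels between them. At slot $d$, every qubit is depolarized with probability $\alpha_d>0$. A final measurement gives each site a *record* from a finite set, and the record includes the site's class. The number $D$, the rates $\alpha_d$ and the set of records do not depend on $n$.

Fix an orthonormal basis of $\mathbb C^2$ for each class and slot. Choose $k$ sites. At each of their slots, replace the noise by a map
$$\rho\mapsto\langle u^+|\rho|u^-\rangle\,|z^+\rangle\langle z^-|,$$
and compute the final trace restricted to prescribed values of their records. These numbers form a matrix, the *tensor* of the $k$ sites. It is block diagonal in the records, with rows indexed by all the $(u^+,z^+)$ and columns by all the $(u^-,z^-)$.

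Each block is a Gram matrix, so a tensor $W$ is positive semidefinite. By linearity, inserting arbitrary maps with joint Choi matrix $\Phi$ gives the value $\operatorname{Tr}(W\Phi^{\mathsf T})$.

Let $W^{(k)}$ be the tensor of $k$ distinct uniformly random sites, averaged over all randomness in the process.

**Lemma 4.2.** *Along a subsequence, $W^{(k)}\to\int W^{\otimes k}d\nu(W)$ for every $k$. Here $\nu$ is a compactly supported probability measure on positive semidefinite one-site matrices.*

*Proof.* Let $\mathcal D$ be the transposed Choi matrix of the noise at one site, tensored with the identity on its record. It is positive definite because every $\alpha_d>0$. The matrix $(\mathcal D^{1/2})^{\otimes n}W^{(n)}(\mathcal D^{1/2})^{\otimes n}$ is a permutation-invariant state. Tracing out a site amounts to putting its noise back. So the $k$-site marginal is $(\mathcal D^{1/2})^{\otimes k}W^{(k)}(\mathcal D^{1/2})^{\otimes k}$. Apply Lemma 2.3 and undo the conjugation. ∎

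We record a consequence for later use. Dilate the process to a unitary evolution of a vector $\psi$. For $j\in[p]$, let $O^j_i(t)$ be the Heisenberg picture of a one-site Hermitian observable just before slot $t$. The observable has norm at most $5$ and is given by the same rule at all sites. It may depend on a part of the site's record that has been written by slot $t$ and is untouched afterwards.

**Lemma 4.3.** *For $\nu$-almost every $W$ there are vectors $v_W^j(t)$ of norm at most $5$ with the following property. For all scalars $\lambda_t$, all $T\subseteq[p]$, and uniformly random distinct sites $i_j$,*
$$\mathbb E\Big\|\sum_t\lambda_t\prod_{j\in T}O^j_{i_j}(t)\psi\Big\|^2\longrightarrow\int\Big\|\sum_t\lambda_t\bigotimes_{j\in T}v_W^j(t)\Big\|^2d\nu.$$

*Proof.* Let $C_W^j(t,s)$ be the value of $W$ when, before the noise, we multiply on the left by $O^j$ at slot $s$ and on the right by $O^j$ at slot $t$. By Lemma 4.2, the left side tends to $\int\sum_{s,t}\bar\lambda_t\lambda_s\prod_{j\in T}C_W^j(t,s)\,d\nu$.

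The insertion that defines $\sum_{s,t}\bar\lambda_t\lambda_sC_W^j(t,s)$ has a positive semidefinite Choi matrix. Hence $C_W^j$ is the Gram matrix of some vectors $v_W^j(t)$. Using $k$ sites gives $\int C_W^j(t,t)^kd\nu\le25^k$ for all $k$, which bounds their norms. ∎

### 4.2 From protocols to circuits

A *pattern* $\pi$ is a set of $p$ colors together with some $a\in[3]^p$. Let $\bar H_J^\pi$ be the corresponding part of $\bar H_J$. Each qubit enters $\bar H_J^\pi(A)$ through at most one Pauli, so this operator is diagonal in a product basis. A *layer* of $J$ is a unitary $\exp(i\eta\bar H_J^\pi(A))$.

A *$J$-protocol* is a process in which each slot $d<D$ is followed immediately by a layer of $J$, with angle $\eta_d$ and pattern $\pi_d$ independent of $n$. The initial state and all other channels are independent of $J$, but are otherwise unrestricted. The record is just the class. The output is the state that enters the last slot.

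**Theorem 4.4.** *Let $\rho_J$ be the output of a $J$-protocol. There are a constant $K$ and states $\tilde\rho_J\in\mathcal C_K$ such that, along a subsequence,*
$$\mathbb E\langle G_J\rangle_{\tilde\rho_J}\ge\mathbb E\langle G_J\rangle_{\rho_J}-o(n).$$

We use the realization theorem for quantum combs. For a one-site matrix $W$, form $L_d(W)$ by tracing out the slots after $d$ and then subtracting the component proportional to the identity in the index $z_d$. Call $W$ *valid* if:

- $W\succeq0$;
- the block of class $c$ has trace $2^Df_c$;
- $L_d(W)=0$ for all $d$.

If $W$ is valid and $f_c>0$, then the block of class $c$, divided by $f_c$, is the tensor of a one-qubit process with a finite-dimensional environment [GW07, CDP09].

*Proof of Theorem 4.4.* At each slot, use bases that diagonalize the following layer. Let $\nu$ be given by Lemma 4.2.

**Step 1: the energy is a function of $W$.** The derivative of a layer in $J_{I,a}$ is either zero or inserts the map $i\eta_dn^{-(p-1)/2}[V_{I,a}(A),\cdot\,]$ at slot $d$. By Gaussian integration by parts, $n^{-1}\mathbb E\langle\bar H_J(A)\rangle$ is therefore a fixed linear function of $W^{(p)}$, up to $o(1)$. The terms $h\cdot A$ and $P$ are likewise functions of $W^{(1)}$ and $W^{(2)}$. So
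$$n^{-1}\mathbb E\langle G_J\rangle_{\rho_J}\to\int e(W)\,d\nu,\tag5$$
where the continuous function $e$ depends only on the labelling data, the noise rates and the layers.

**Step 2: cutting a site.** Call $x=(c,z_1^\pm,\dots,z_D^\pm)$ a *history*. Consider a rainbow tuple $I$ with histories $x_I$, and let $a_d$ be the Pauli string of $\pi_d$. If the colors of $I$ are those of $\pi_d$, let $y_d$ be the eigenvalue of $V_{I,a_d}(A)$ at $z_d^+$ minus its eigenvalue at $z_d^-$. Otherwise let $y_d=0$.

The layers multiply each entry of the $n$-site tensor by a phase. The coupling $J_I$ contributes $\exp(in^{-(p-1)/2}\sum_d\eta_dJ_{I,a_d}y_d)$. Its average is $\exp(-n^{-(p-1)}\varphi(x_I))$, where
$$\varphi(x_I)=\frac12\sum_{d,d'}\eta_d\eta_{d'}\,\Xi_{a_d,a_{d'}}\,y_dy_{d'}.\tag6$$
Extend $\varphi$ by zero to tuples that are not rainbow. It is a symmetric function of the $p$ histories, because the colors determine the order of the sites.

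To *cut* a site is to delete every coupling containing it. Cutting a set of sites multiplies the averaged tensor entrywise by $\exp(n^{-(p-1)}\sum_I\varphi(x_I))$, where the sum is over the $I$ that meet the set.

Let $q_W(x)$ be the value of $W$ on class $c$ and on the maps that apply the noise and then multiply by $|z_d^+\rangle\langle z_d^+|$ on the left and $|z_d^-\rangle\langle z_d^-|$ on the right. Define
$$\Psi_W(x)=\frac1{(p-1)!}\sum_{x_2,\dots,x_p}\varphi(x,x_2,\dots,x_p)\prod_{j=2}^pq_W(x_j).$$
Let $W^\circ$ be the entrywise product of $W$ and $e^{\Psi_W}$. We claim that the tensor of $k$ random cut sites and $l$ further random sites converges to
$$\int(W^\circ)^{\otimes k}\otimes W^{\otimes l}\,d\nu.\tag7$$

To see this, expand the exponential. The term of order $j$ is a sum over at most $(kn^{p-1})^j$ sequences of tuples, each with weight $n^{-j(p-1)}/j!$. A sequence involves at most $pj$ sites. For fixed histories of these sites, the value of the process has modulus at most $1$, since all inserted maps contract the trace norm. The term of order $j$ is thus at most $O(1)^j/j!$, uniformly in $n$.

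For fixed $j$, all but an $O(1/n)$ fraction of the sequences have the following form: each tuple contains one cut site, and its other $p-1$ sites appear nowhere else and are not among the $k+l$ chosen sites. Lemma 4.2 evaluates these terms. Dominated convergence gives (7).

**Step 3: $W$ and $W^\circ$ are valid almost surely.** The matrices (7) are positive semidefinite. Let $f\ge0$ be continuous. Tomography on $l$ copies gives matrices $E_l\succeq0$ with $\operatorname{Tr}(E_lW^{\otimes l})\to f(W)$ uniformly on the support of $\nu$. Hence $\int f(W)W^\circ d\nu\succeq0$ for every such $f$, and $W^\circ\succeq0$ almost surely.

In the tensor of any two sites, tracing out their slots after $d$ leaves the identity in both indices $z_d$. This holds because the later channels preserve the trace. So (7) gives
$$\int L_d(W^\circ)\otimes L_d(W^\circ)\,d\nu=0.$$
Since $L_d(W^\circ)$ is Hermitian, taking the trace against the swap shows that it vanishes almost surely. Similarly, the trace of the block of class $c$ has mean $2^Df_c$ and second moment $(2^Df_c)^2$, so it is constant. The same arguments apply to $W$.

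**Step 4: $W^\circ$ determines $W$.** Suppose both are valid. Write $q^{\le d}$ for the marginal of $q$ on the class and the first $d$ slots. For a valid tensor, $q^{\le d}$ vanishes unless $z_d^+=z_d^-$. Indeed, summing over the later slots restores maps that preserve the trace.

Split $\Psi_W=\sum_d\Psi_W^d$ according to the later of the two slots in (6). Then $\Psi_W^d(x)$ depends only on $q_W^{\le d}$, the class, and the first $d$ slots of $x$. It vanishes when $x$ has $z_d^+=z_d^-$, because then $y_d=0$ in every nonzero term.

Now sum the identity $q_W=q_{W^\circ}e^{-\Psi_W}$ over the slots $D,D-1,\dots,d+1$ in turn. This gives
$$q_W^{\le d}=q_{W^\circ}^{\le d}\exp\Big(-\sum_{d'<d}\Psi_W^{d'}\Big).$$
By induction on $d$, the matrix $W^\circ$ determines $q_W$. It therefore determines $\Psi_W$ and $W$.

**Step 5: the circuit.** Choose $W$ such that $W$ and $W^\circ$ are valid and $e(W)\ge\int e\,d\nu$. Give every site a private finite-dimensional environment that realizes the block of $W^\circ$ for its class. Use any environment if $f_c=0$. Keep the same noise and the same layers of $J$. This is a new $J$-protocol, with output $\tilde\rho_J$.

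Apply Steps 1–3 to it, along a further subsequence, and call the resulting measure $\tilde\nu$. Cut sites now evolve independently. So (7) gives $\int(\tilde W^\circ)^{\otimes k}d\tilde\nu=(W^\circ)^{\otimes k}$ for $k=1,2$. Hence $\tilde W^\circ=W^\circ$ almost surely, and Step 4 gives $\tilde W=W$. By (5), the energy per qubit of the new protocol tends to $e(W)$.

The private environments and the noise use $O(n)$ gates and constant depth. After a one-qubit change of basis, a layer is a product of $O(n^p)$ diagonal $p$-qubit gates. We parallelize it as in [HŠ05]. Copy each basis value $O(n^{p-1})$ times with a tree of CNOT gates, apply all the diagonal gates at once, and undo the copying. This takes size $O(n^p)$ and depth $O(\log n)$. There are constantly many layers. ∎

## 5 Rotating the Disorder

We now construct the protocol. The labellings are convergent and $\zeta$-tight throughout.

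**Theorem 5.1.** *Along a subsequence, there is a $J$-protocol whose output satisfies $\mathbb E\langle G_J\rangle_{\rho_J}\ge\mathbb EF_w-e^{C/\kappa}\zeta n$.*

- Section 5.1 describes one stage of the protocol.
- Section 5.2 analyzes it.
- Section 5.3 chains the stages together.

Let $J^0,J^1$ be independent copies of the couplings, and put
$$J(\theta)=\cos\theta\,J^0+\sin\theta\,J^1,\qquad J'(\theta)=-\sin\theta\,J^0+\cos\theta\,J^1.$$
These are again independent copies. The *deficit* of a random state $\rho$ at angle $\theta$ is
$$n^{-1}\big(\mathbb EF_w-\mathbb E\langle G_{J(\theta)}\rangle_\rho\big)\ge0.$$

Call $\rho$ *regular* if, for $j\le3$, its partial derivatives of order $j$ in the underlying standard Gaussians have trace norm $O(n^{-j(p-1)/2})$. Gibbs states of $G_{J^0}$ at a fixed temperature are regular, by Duhamel's formula and Hölder's inequality. Layers preserve regularity, as do channels that do not depend on the couplings. The new constants depend only on the old ones and on the sum of the absolute values of the layer angles.

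### 5.1 One stage

A stage runs for a time $L$ at a fixed angle $\theta$. It attaches two kinds of ancillas to every site $i$ and axis $a$.

**Cooling qubits.** For each integer $M<k\le M'$ we attach $Z$ qubits in the state $|0\rangle$. With $s=|0\rangle\langle1|$, each has Hamiltonian
$$\omega_ks^\dagger s+\mu_kA_i^a(s+s^\dagger),\qquad\omega_k=\frac{2\pi k}L,\qquad\mu_k^2=\frac{\sqrt M}{Z\omega_kL^2}.$$
Let $\mathsf B$ be the sum of all the terms $\omega_ks^\dagger s$.

**Pointers.** Divide $[0,L]$ into $U$ equal windows. For each window we attach a particle on the line, with position $X$ and momentum $Y$. Its initial wave function is smooth and supported in $[-1/U,1/U]$. Its Hamiltonian is $(U/L)A_i^aY$ during that window and zero otherwise.

Let $\mathsf H$ be $-G_{J(\theta)}$ plus all the ancilla terms. Split it into *pieces*: one operator $-\bar H^\pi_{J(\theta)}(A)$ for each pattern, the penalty $\Lambda P$, and the sum of the remaining on-site terms. A *step* evolves under each piece in turn for a time $\Delta$, where $\Delta$ divides $L/U$. Every layer is preceded by a slot with noise rate $\alpha$.

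The clock $t\in[0,L]$ advances only during the on-site piece. Let $\rho(t)$ be the state of the $n$ qubits at the start of the step beginning at time $t$. We write $\operatorname{avg}_t$ for the average over $t\in\{0,\Delta,\dots,L-\Delta\}$.

**Lemma 5.2 (Stage lemma).** *Suppose the input is regular and has deficit at most $\mathsf D$ at angle $\theta$. For every $\gamma>0$, the parameters can be chosen independently of $n$ so that the following holds for large $n$. Every $\rho(t)$ has deficit at most $\mathsf D+\gamma$, and*
$$\frac1n\Big|\operatorname{avg}_t\mathbb E\langle\bar H_{J'(\theta)}(A)\rangle_{\rho(t)}\Big|\le\frac{C(\mathsf D+\gamma)}\kappa.$$

### 5.2 Proof of the stage lemma

We introduce one more parameter, a time scale $\tau=\lambda L$. Call a quantity *negligible* if it tends to zero when upper limits are taken in the following order, from first to last:
$$n\to\infty,\quad\alpha\to0,\quad\Delta\to0,\quad Z\to\infty,\quad M'\to\infty,\quad L\to\infty,\quad U\to\infty,\quad\lambda\to0,\quad M\to\infty.$$

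Purify the input and dilate the noise. Let $\psi$ be the initial vector, and use the Heisenberg picture. We regard $\mathbf A(t)=(A_i^a(t)\psi)_{i,a}$ as a vector in the Hilbert space with norm
$$\|\xi\|_*^2=\frac1n\mathbb E\sum_{i,a}\|\xi_i^a\|^2.$$
Expand $\mathbf A(t)=\sum_k\hat{\mathbf A}(k)e^{2\pi ikt/L}$ on $[0,L]$. The *mass* of a function on a set of frequencies is the sum of the squared norms of those Fourier coefficients.

The errors from the steps and the noise are bounded in Appendix A.2.

**Lemma 5.3.** *(a) One step changes $\mathbb E\langle\mathsf H\rangle$ by $O((\Delta^2+\alpha)n)$, with a constant independent of $\Delta$ and $\alpha$.*

*(b) If $\alpha\le\Delta^2$, then $\|\mathbf A(t)-\mathbf A(t')\|_*\le\Gamma\log M'\cdot(|t-t'|+\Delta)$, where $\Gamma$ is independent of $M',Z,\Delta,\alpha$ and $n$.*

**Claim 5.4 (Energy).** *Let $\mathsf D(t)$ be the deficit at time $t\in\{0,\Delta,\dots,L\}$. Then $\mathsf D(t)+\frac1{2n}\mathbb E\langle\mathsf B(t)\rangle\le\mathsf D+\text{negligible}$.*

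*Proof.* By Lemma 5.3(a), the steps change $\mathbb E\langle\mathsf H\rangle/n$ negligibly in total. Switching the pointers on and off changes it by at most $CU^2\,\mathbb E|Y|/L$. This is negligible because $\mathbb E|Y|$ depends only on $U$.

For each cooling qubit, in any state,
$$|\langle\mu_kA_i^a(s+s^\dagger)\rangle|\le4\mu_k\langle s^\dagger s\rangle^{1/2}\le\tfrac12\omega_k\langle s^\dagger s\rangle+8\mu_k^2/\omega_k.$$
At one site the last terms sum to at most $24\sqrt M\sum_{k>M}(2\pi k)^{-2}\le M^{-1/2}$. All the cooling terms have mean zero at time $0$. The claim follows. ∎

This proves the first assertion of the stage lemma. It also shows that the cooling qubits absorb a bounded amount of energy, which we use next.

**Claim 5.5 (Negative frequencies).** *The mass of $\mathbf A$ on $k<-M$ is negligible.*

*Proof.* The operator $s$ commutes with the layers, the penalty and the noise. It therefore obeys
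$$\dot s=-i\omega_ks-i\mu_kA_i^a(1-2s^\dagger s),\qquad s(0)\psi=0.$$
This gives $\|s(t)\psi\|\le2\mu_kL$. Integrating once more,
$$\|s(L)\psi\|\ge\mu_kL\Big(\Big\|\frac1L\int_0^Le^{i\omega_kt}A_i^a(t)\psi\,dt\Big\|-8\mu_kL\Big).$$
Since $Z\omega_k\mu_k^2L^2=\sqrt M$, summing over the cooling qubits yields
$$\frac1n\mathbb E\langle\mathsf B(L)\rangle\ge\sqrt M\sum_{M<k\le M'}\Big(\tfrac12\|\hat{\mathbf A}(-k)\|_*^2-C\mu_k^2L^2\Big).$$
The left side is at most $2\mathsf D$ plus a negligible quantity, and $\mu_k\to0$ as $Z\to\infty$. So the mass on $-M'\le k<-M$ is negligible.

For $|k|>M'$, the average of $|e^{2\pi iku/L}-1|^2$ over $u\in[0,L/M']$ is at least $1$. Compare $\mathbf A$ with its cyclic shifts by these $u$. By Parseval's identity and Lemma 5.3(b), the mass on $|k|>M'$ is at most
$$(\Gamma\log M')^2(L/M'+\Delta)^2+C/M',$$
which is negligible. ∎

We now use the pointers to record the slow part of $A$. During its window, a pointer satisfies $\dot X=(U/L)A_i^a$. Its final position is therefore $X(0)$ plus the window average of $A_i^a(t)$.

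This position lies in $[-3,3]$. Indeed, for real $u$, the derivative of $\langle e^{2uX}\rangle$ is at most $4|u|(U/L)\langle e^{2uX}\rangle$. Hence the final value of $\langle e^{2uX}\rangle$ is at most $e^{6|u|}$ for every $u$. Round the position toward zero to a multiple of $1/U$ and call the result the *reading*. The class and the readings make up the record of a site.

Let $\tilde X_i^a(t')$ be the reading of the window containing $t'$. Let $t_-$ be the start of the window containing $t$. Define
$$r_i^a(t)=\frac1\tau\int_0^{t_-}e^{-(t_--t')/\tau}\tilde X_i^a(t')\,dt',\qquad\mathbf r(t)=(r_i^a(t)\psi)_{i,a}.$$
The $r_i^a(t)$ are functions of finished pointers. They commute with each other and with $A(t)$, and they are bounded by $3$.

**Claim 5.6 (The slow part).** *The mass of $\mathbf r$ on $k<-M$ and the mass of $\mathbf A-\mathbf r$ on $k\le pM$ are negligible. Moreover,*
$$\kappa\operatorname{avg}_t\|\mathbf r(t)\|_*^2\le\mathsf D+\text{negligible}.$$

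*Proof.* The vector $\mathbf r(t)$ is within $C/(U\lambda)$ of $\tau^{-1}\int_0^te^{-(t-t')/\tau}\mathbf A(t')\,dt'$. Extending $\mathbf A$ periodically and integrating from $-\infty$ changes this by at most $Ce^{-t/\tau}$. So, up to an error of negligible total mass,
$$\hat{\mathbf r}(k)=\frac{\hat{\mathbf A}(k)}{1+2\pi ik\lambda}.$$
The two mass bounds follow from Claim 5.5, since $\lambda\to0$ before $M\to\infty$.

By Lemma 5.3(b), we may replace $\mathbf A(t)$ by its value at the start of the current step, at negligible cost. We do so from now on. For real $x$ we have $\operatorname{Re}\frac1{1+ix}=\big|\frac1{1+ix}\big|^2$. By Parseval's identity, it follows that
$$\operatorname{avg}_t\big(\operatorname{Re}\langle\mathbf r(t),\mathbf A(t)\rangle_*-\|\mathbf r(t)\|_*^2\big)\quad\text{is negligible.}\tag8$$

Condition on the couplings and on the value $r$ of $r(t)$. Let $x$ be the conditional mean of $A$. Since $|x|^2\ge2r\cdot x-|r|^2$, the conditional state satisfies
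$$\langle G_{J(\theta)}\rangle+\kappa(2r\cdot x-|r|^2)\le F_w(J(\theta)).$$
Averaging gives $\kappa(2\operatorname{Re}\langle\mathbf r(t),\mathbf A(t)\rangle_*-\|\mathbf r(t)\|_*^2)\le\mathsf D(t)$. Conclude with (8) and Claim 5.4. ∎

It remains to show that only the slow part feels the independent couplings $J'=J'(\theta)$.

**Claim 5.7.** *The quantity $n^{-1}\operatorname{avg}_t\mathbb E\langle\bar H_{J'}(A(t))-\bar H_{J'}(r(t))\rangle$ is negligible.*

*Proof.* Condition on $J(\theta)$. The operations of the stage are then fixed, and only the $n$-qubit input depends on $J'$. Let
$$B_{I,a}=\operatorname{avg}_t\big[V_{I,a}(A(t))-V_{I,a}(r(t))\big].$$
Compress these operators to the input qubits, using the fixed initial state of the ancillas. The square of a compression is at most the compression of the square. So Lemma 2.1 bounds the quantity in the claim by
$$C\Big(n^{-p}\sum_{I,a}\mathbb E\|B_{I,a}\psi\|^2\Big)^{1/2}.$$

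By telescoping, $V_{I,a}(A)-V_{I,a}(r)$ is a sum of at most $C$ products of $p$ one-site factors. In each product, one factor is a coordinate of $A-r$, and the others are coordinates of $A$, $r$ or $m$. For each product, enlarge the sum over $I$ to all ordered tuples of distinct sites. Apply Lemma 4.3 along a subsequence attaining the upper limit in $n$. It then suffices to bound
$$\int\big\|\operatorname{avg}_tv^1_W(t)\otimes\cdots\otimes v^p_W(t)\big\|^2d\nu,$$
where $v^1$ corresponds to the factor $A-r$.

View each $v^j_W$ as a step function on $[0,L]$. Project $v^1_W$ onto the frequencies $k>pM$, and project every other $v^j_W$ onto $k\ge-M$. The tensor product of the projections has only positive frequencies, so its average is zero.

By M. Riesz's theorem, these projections are bounded on Hilbert-valued $L^{2(p-1)}$, uniformly in the cutoff. Replace the factors one at a time and use Hölder's inequality. This bounds the integrand by $C$ times the total mass removed by the projections. By Lemma 4.3 with $|T|=1$, the $\nu$-average of that mass is controlled by the corresponding masses of $\mathbf A$, $\mathbf r$ and $\mathbf A-\mathbf r$. These are negligible by Claims 5.5 and 5.6. The constant factors $m$ lose no mass. ∎

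Finally, (2) gives $|\bar H_{J'}(r)|\le C|r|^2$ for good $J'$ and $r\in[-3,3]^{3n}$. Together with Claims 5.6 and 5.7, this proves Lemma 5.2. ∎

### 5.3 Chaining the stages

*Proof of Theorem 5.1.* Start from the state proportional to $\exp(G_{J^0}/\zeta)$. Its energy is within $\zeta n$ of $\lambda_{\max}(G_{J^0})$. By tightness, its deficit at angle $0$ is at most $\mathsf D_0=2\zeta$.

Let $S=\lceil1/\zeta\rceil$, $\vartheta=\pi/(2S)$ and $\gamma=\zeta/S$. Suppose we have a regular state with deficit at most $\mathsf D_j$ at angle $\theta=j\vartheta$. Run the stage from Lemma 5.2. We have
$$G_{J(\theta+\vartheta)}-G_{J(\theta)}=\sin\vartheta\,\bar H_{J'(\theta)}(A)+(\cos\vartheta-1)\bar H_{J(\theta)}(A),$$
and $\mathbb E\|\bar H_{J(\theta)}(A)\|\le Cn$. So the deficit of $\rho(t)$ at angle $\theta+\vartheta$ is, on average over $t$, at most
$$\mathsf D_{j+1}=(1+C\vartheta/\kappa)(\mathsf D_j+\gamma)+C\vartheta^2.$$
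Some deterministic $t$ does as well as the average, and along a subsequence this $t$ does not depend on $n$. Stop the stage at time $t$ and discard its ancillas. The resulting state is regular.

After $S$ stages we reach $J(\pi/2)=J^1$ with deficit $\mathsf D_S\le e^{C/\kappa}\zeta$. Each layer of $J(\theta)$ factors as a layer of $J^1$ followed by a layer of $J^0$. Nothing else depends on $J^1$. After adding a final slot, we have a $J^1$-protocol. ∎

*Proof of Proposition 3.3.* Suppose that no $K$ works. Then there are sizes $n_K\to\infty$ and $\zeta$-tight labellings for which no family in $\mathcal C_K$ meets the bound. There are finitely many choices of $(m_c,h_c)$, so we may pass to a convergent subsequence.

Theorems 5.1 and 4.4 give a fixed $K_0$ and families in $\mathcal C_{K_0}$ that meet the bound for infinitely many of these labellings, provided the constant $C$ in the proposition exceeds the one in Theorem 5.1. This is a contradiction, since $\mathcal C_{K_0}\subseteq\mathcal C_K$ for $K\ge K_0$. ∎

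## A Omitted Proofs

### A.1 Proof of Lemma 3.7

We first remove the part of the couplings that acts as a random external field. We then show that the remaining optimum has variance $o(n)$.

**Projecting the couplings.** For each pattern, the couplings form a tensor with $p$ legs, one for each color. Let $\Pi$ be the orthogonal projection that averages a vector over each class. Let $Q$ act on these tensors by
$$Q=\sum_{T\subseteq[p],\,|T|\ge2}\ \bigotimes_{j\in T}(1-\Pi)\bigotimes_{j\notin T}\Pi.$$
This is an orthogonal projection, and it commutes with $\Xi^{1/2}$. We claim that if $\Lambda(R,\delta)$ is large enough, then for good $J$ and every labelling,
$$\pm\bar H_{(1-Q)J}(A)\preceq\tfrac\Lambda2P+\delta n.\tag9$$

Each term of $1-Q$ applies $\Pi$ to at least $p-1$ legs. Expand those $p-1$ legs in the unit vectors $u_c=\mathbf 1_c/\sqrt{n_c}$, where $n_c$ is the size of class $c$. Since $J$ is good, the remaining leg carries a vector of norm at most $C\sqrt n$.

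Every monomial of $V_{I,a}$ has at least two factors of $A$, so one of them is contracted with some $u_c$. Thus $\bar H_{(1-Q)J}(A)$ is a sum of at most $CN^p$ terms $(u_c\cdot A^a)B$. Here $B$ commutes with $u_c\cdot A^a$, and
$$\|B\|\le n^{-\frac{p-1}2}\cdot Cn\cdot(2\sqrt n)^{p-2}\le C\sqrt n.$$
In any state,
$$\langle(u_c\cdot A^a)^2\rangle\le\min\big(4n_c,\ n\langle P\rangle/n_c\big)\le2\sqrt{n\langle P\rangle}.$$
Hence $|\langle\bar H_{(1-Q)J}(A)\rangle|\le CN^pn(\langle P\rangle/n)^{1/4}$. Young's inequality gives (9).

**Smoothing.** Let $\mathcal Y$ be a $\delta$-grid in $[-2,2]$ and let $\beta=\delta^{-2}$. Define
$$\phi(g)=\frac1\beta\log\sum_{y\in\mathcal Y^{3n}}\operatorname{Tr}\exp\Big(\beta\big(G_J^0-\tfrac\Lambda2P+2\kappa\,y\cdot A-\kappa|y|^2\big)\Big),\qquad f(g)=\phi(Qg).$$
Since $|x|^2=\max_y(2y\cdot x-|y|^2)$ over real vectors $y$, the value $f(g)$ is within $C\delta n$ of
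$$\max_\rho\big[\langle G^0_{QJ}-\tfrac\Lambda2P\rangle_\rho+\kappa|\langle A\rangle_\rho|^2\big].$$
By (9), for good $J$,
$$F_w(J)-C\delta n\le f(g)\le\max_\rho\big[\langle G_J^0\rangle_\rho+\kappa|\langle A\rangle_\rho|^2\big]+C\delta n.\tag{10}$$

The function $f$ is convex and satisfies $|\nabla f|^2\le Cn$. We show below that $\operatorname{Var}f=o(n)$, uniformly in $w$. Lemma 2.2 then gives $\Pr(f<\mathbb Ef-\delta n)\le e^{-\omega(n)}$. A union bound over the $O(N^n)$ labellings, combined with (10), proves the lemma.

**The variance.** Let $a_k=\|\mathbb E\nabla^kf\|^2/k!$, using the Euclidean norm on tensors. The Hermite expansion gives
$$\operatorname{Var}f=\sum_{k\ge1}a_k,\qquad\sum_{k\ge1}ka_k=\mathbb E|\nabla f|^2\le Cn.$$
It therefore suffices to prove $a_k=O(1)$ for each fixed $k$.

We have $\mathbb E\nabla^kf=Q^{\otimes k}\mathsf T$, where $\mathsf T=\mathbb E[(\nabla^k\phi)(Qg)]$. By Duhamel's formula and Hölder's inequality, the entries of $\mathsf T$ are $O(n^{-k(p-1)/2})$.

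An entry of $\mathsf T$ has $kp$ site indices, grouped into $k$ tuples. The tensor is invariant under permutations of the sites within classes. So, given the Pauli indices, an entry depends only on the classes of its site indices and on which of them are equal. By inclusion–exclusion, $\mathsf T$ is a combination of $O(1)$ indicator tensors with coefficients $O(n^{-k(p-1)/2})$. Each indicator is specified by a partition of the $kp$ positions. It requires the indices in each block to be equal and to lie in a prescribed class, and it imposes no inequalities.

If some tuple has at least $p-1$ positions that are singleton blocks, then $\Pi$ fixes those legs, and $Q$ annihilates the indicator. Otherwise the number $s$ of singleton blocks is at most $k(p-2)$. The total number of blocks is then at most
$$s+\frac{kp-s}2\le k(p-1),$$
so the indicator has squared norm at most $n^{k(p-1)}$. Every surviving term therefore has norm $O(1)$, and $a_k=O(1)$. ∎

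### A.2 Proof of Lemma 5.3

The pointer momenta commute with the evolution and with all the observables used here. We may treat them as independent random numbers with finite moments of all orders. The bounds below are polynomial in these numbers. All intermediate states are regular, with constants independent of $M',Z,\Delta$ and $\alpha$.

Write $\mathsf H$ as a sum of Gaussian terms, two-site penalty terms and on-site terms. Give them *weights* $n^{-(p-1)}$, $n^{-1}$ and $1$ respectively. The terms that touch a given site have total weight $O(1)$.

Consider the expected value of a product of at most three terms, and integrate by parts in its Gaussian coefficients. Each coefficient carries a factor $n^{-(p-1)/2}$. Either it differentiates the state, which supplies a second such factor, or it pairs with another coefficient on the same tuple. So each contribution is bounded by a constant times the product of the weights, where two paired terms share their support and count once.

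A nested commutator vanishes unless its supports are connected. Summing the weights, for any pieces $\mathsf H_j,\mathsf H_k$ and any intermediate state,
$$\mathbb E\langle[\mathsf H_j,[\mathsf H_k,\mathsf H]]\rangle=O(n).\tag{11}$$

**Part (a).** While the piece $\mathsf H_k$ acts, $\mathbb E\langle\mathsf H\rangle$ changes at rate $\mathbb E\langle i[\mathsf H_k,\mathsf H]\rangle$. The noise changes each term, and each commutator of two terms, by $O(\alpha)$ times its norm. By the same counting, one slot changes both $\mathbb E\langle\mathsf H\rangle$ and these rates by $O(\alpha n)$.

Together with (11), this shows that each rate stays within $O((\Delta+\alpha)n)$ of its value at the start of the step. Those initial rates sum to $\mathbb E\langle i[\mathsf H,\mathsf H]\rangle=0$. Part (a) follows.

**Part (b).** While $\mathsf H_k$ acts, the squared speed of $A_i^a(t)\psi$ is the mean of $[\mathsf H_k,A_i^a]^\dagger[\mathsf H_k,A_i^a]$ in the current state. For a layer or the penalty, the counting above bounds its expectation by a constant independent of $M',Z,\Delta$ and $\alpha$. The same is true of the field $h$ and the pointers.

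For the cooling qubits attached to one site and axis, put $\mathsf s=\sum\mu_ks$. We have $\sum_kZ\mu_k^2\le\sqrt M\log M'/L$. The equation of motion in Claim 5.5 gives $\|s(t)\psi\|\le2\mu_kL$ without using the present lemma. Hence
$$\|\mathsf s(t)\psi\|\le2L\sum_kZ\mu_k^2,\qquad\|\mathsf s(t)^\dagger\psi\|^2\le\|\mathsf s(t)\psi\|^2+\sum_kZ\mu_k^2.$$
The cooling qubits thus contribute a speed of at most a constant times $\log M'$, where the constant depends only on $M$ and $L$.

Finally, the dilated noise at site $i$ moves $A_i^a(t)\psi$ by at most $C\sqrt\alpha\le C\Delta$, and the noise at other sites does not move it. Summing over the steps between $t$ and $t'$ proves (b). ∎
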